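\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\DD{{\mathbb D}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cJ{{\mathcal J}}
\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\newcommand{\pf}[1]{\medskip\noindent{\sc #1}}
\newcommand{\st}[1]{\medskip\noindent\emph{#1}}
\newcommand{\rmk}[1]{\medskip\noindent\textbf{Remark #1:}}
\newcommand{\done}{\hfill$\bullet$\medskip}

\title{\bf Unconditional bounds and global regularity for thermal fluid equations}
\author{Claude}
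\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Navier-Stokes equations with viscous heating on the three dimensional torus, when viscosity and conductivity are proportional to the square root of the temperature. Tarfulea bounded a weighted enstrophy for this system, assuming that the temperature remains a Muckenhoupt weight and that the conductivity is large compared with the viscosity. We remove both assumptions. For data of any size and every Prandtl number, the enstrophy and the Fisher information of the temperature are bounded uniformly in time, and global strong solutions exist. If the Prandtl number is below an absolute constant, we prove that all smooth data give rise to global smooth solutions. We also extend Tarfulea's bound for a compressible model to the whole range of its parameters.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

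\noindent Friction heats a fluid, and a gas becomes more viscous when heated. One may hope that this feedback prevents singularities. For the incompressible Navier-Stokes-Fourier system with temperature-dependent coefficients, the large data theory mostly concerns weak solutions \cite{BFM} and their partial regularity \cite{Con}. Global regular solutions are known when the initial temperature is sufficiently high \cite{MS}.

Tarfulea \cite{T} proposed to exploit the feedback in the system
\begin{align}
&\partial_t u+u\cdot\nabla u+\nabla p-\nu\dv(\theta\nabla u)=0,\qquad \dv u=0,\label{NS}\\
&\partial_t(\theta^2)+u\cdot\nabla(\theta^2)-\kappa\dv(\theta\nabla(\theta^2))=\nu\theta|\nabla u|^2\label{Temp}
\end{align}
on $\TT^3=\RR^3/\mathbb Z^3$. Here $\theta^2$ is the temperature, $\nu,\kappa>0$ are constants, $\nu/\kappa$ is the Prandtl number, and $K=1+\kappa/\nu$. The initial velocity $u_0$ is divergence-free with mean zero, and $\theta_0\ge1$. Any positive lower bound on $\theta_0$ would do, because $(u,\theta)\mapsto A^{-1}(u,\theta)(x,t/A)$ is a symmetry. With the notation
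$$U=(u,\theta),\qquad H=\tfrac12|\nabla u|^2,\qquad q=|\nabla\theta|^2,\qquad \cP\theta=\theta\Delta\theta+2q,$$
equation \eqref{Temp} becomes
\begin{equation}\label{Thet}
\partial_t\theta+u\cdot\nabla\theta=\kappa\cP\theta+\nu H .
\end{equation}

Theorem 1.1 of \cite{T} bounds $\int\theta^{-1/K}|\nabla u|^2dx$ by a linear function of time. It has two hypotheses: the Muckenhoupt $A_2$ constant of $\theta^{3/2}$ stays below some $M$, and $K\ge\max(L(M),2)$. The first is an assumption on the unknown solution and serves to control the pressure. The range of $K$ near $1$ and global well-posedness are left open in \cite{T}, and we know of no later work that settles them or removes the first hypothesis.

Our first result needs neither hypothesis. It is proved in Section 2. Set
$$E=\tfrac12\|u_0\|_{L^2}^2+\|\theta_0\|_{L^2}^2,\qquad Y(t)=\int_{\TT^3}\big(|\nabla u|^2+|\nabla\theta|^2\big)dx .$$

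\begin{theorem}[Unconditional Bound for Thermal Navier-Stokes Eq.]\label{thm-bound}
Let $\nu,\kappa>0$ be arbitrary, and let $(u,\theta)$ be a smooth solution of \eqref{NS}--\eqref{Temp} on $\TT^3\times[0,T]$ with $\theta_0\ge1$. There is $C=C(\nu,\kappa)$ such that
\begin{equation}\label{main-1}
Y(t)\le C\big(\min\{Y(0),E/t\}+E^4\big),\qquad 0<t\le T .
\end{equation}
For every $s>0$ there is $C_s=C_s(\nu,\kappa)$ such that
\begin{equation}\label{main-2}
\int_0^T\!\!\int_{\TT^3}\big(\theta|\nabla^2U|^2+\theta^{-1-s}|\nabla U|^4\big)dx\,dt\le C_sE\big(Y(0)+E^4\big).
\end{equation}
\end{theorem}

\noindent Since $\theta\ge1$, these estimates control the weighted enstrophy of \cite{T} and, with $s=1/K$, the three dissipation integrals obtained there. They do not depend on $T$. Unlike the bound of \cite{T}, they involve $\|\nabla\theta_0\|_{L^2}$, but for $t>0$ the bound $C(E/t+E^4)$ involves no derivative of the data at all.

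\begin{corollary}[Global Strong Solutions]\label{cor}
For all $\nu,\kappa>0$ and all $u_0,\theta_0\in H^1(\TT^3)$ as above, there is a solution
$$U\in L^\infty(0,\infty;H^1)\cap L^2_{\rm loc}([0,\infty);H^2),\qquad\partial_tU\in L^2_{\rm loc}([0,\infty);L^{3/2}),$$
which has $\theta\ge1$, satisfies \eqref{NS} and \eqref{Thet} almost everywhere, and obeys \eqref{main-1}.
\end{corollary}

For constant viscosity, an $H^1$ bound implies smoothness. That deduction is not available here. Without its transport terms the system is still quasilinear, and it is invariant under $U\mapsto U(\ell x,\ell^2t)$. For this scaling $H^1$ is supercritical in three dimensions. Our second result overcomes this in the regime of large $K$ considered in \cite{T}. It is proved in Section 3.

\begin{theorem}[Global Regularity for Thermal Navier-Stokes Eq.]\label{thm-reg}
There is an absolute constant $K_0$ with the following property. If $K\ge K_0$, then for all $u_0,\theta_0\in C^\infty(\TT^3)$ as above, \eqref{NS}--\eqref{Temp} has a unique smooth solution on $\TT^3\times[0,\infty)$.
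\end{theorem}

\noindent The threshold depends neither on the data nor on $\nu$. It comes from a compactness argument and is not explicit. For $1<K<K_0$ we do not prove that the solutions of Corollary \ref{cor} are smooth or unique.

The second model of \cite{T} is the thermal reduced Burgers system, with a parameter $\gamma\ge2$:
\begin{align}
&\partial_tu+u\cdot\nabla u+\gamma^{-1}(\dv u)u-\nu\dv(\theta\nabla u)=0,\label{B1}\\
&\partial_t(\theta^2)+\dv(u\theta^2)-\kappa\dv(\theta\nabla(\theta^2))=\nu\theta|\nabla u|^2.\label{B2}
\end{align}
Theorem 1.2 of \cite{T} requires $\kappa\ge\nu$ and excludes $2<\gamma<9/4$. Section 4 lifts both restrictions.

\begin{theorem}[Bound for Thermal Reduced Burgers Eq.]\label{thm-B}
Let $\gamma\ge2$, $\nu,\kappa>0$ and $0<s\le1/2$. Every smooth solution of \eqref{B1}--\eqref{B2} on $\TT^3\times[0,T]$ with $\theta_0\ge1$ satisfies
$$Y(T)+\int_0^T\!\!\int_{\TT^3}\big(\theta|\nabla^2U|^2+\theta^{-1-s}|\nabla U|^4\big)dx\,dt\le C(1+Y(0))(1+T)^{28},$$
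where $C$ depends only on $\nu,\kappa,\gamma,s,\|u_0\|_{L^\gamma}$ and $\|\theta_0\|_{L^2}$.
\end{theorem}

Theorem \ref{thm-bound} rests on a cancellation. Testing \eqref{NS} against $-\Delta u$ eliminates the pressure but leaves the term $\nu\int H\Delta\theta$. The derivative of $\frac12\int|\nabla\theta|^2$, a multiple of the Fisher information of the temperature, contains the same term with the opposite sign. The transport terms are then absorbed using the heating, through the evolution of $\int\theta|u|^2$. For Theorem \ref{thm-reg} we rescale around a putative singularity. Theorem \ref{thm-bound} makes transport negligible there. For large $K$ the temperature relaxes much faster than the velocity, and a relaxed temperature yields a second coercive estimate, now for $\Delta u$.

Several ideas have precedents. The use of the heating as a source of coercivity, and the weighted enstrophy in the last step of the proof of Theorem \ref{thm-bound}, are from \cite{T}. Fisher information was used to cancel coupling terms by Winkler \cite{Win} in chemotaxis, and by Bies and Cie\'slak \cite{BC} in thermoelasticity; see also \cite{BCF}. Gess, Sauerbrey and Wu \cite{GSW} work with the $L^2$ distance between pairs formed by the velocity and the square root of the temperature, at constant viscosity. Lederer and Lewandowski \cite{LL} exploit a concave viscosity law in a related stationary model. The rescaling scheme is in the tradition of \cite{GS,Sim}.

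\section{Thermal NSE: the A Priori Bound}

\noindent By Proposition 2.1 of \cite{T} and its proof, smooth solutions satisfy
\begin{equation}\label{energy}
\theta\ge1,\qquad \tfrac12\|u\|_2^2+\|\theta\|_2^2=E\ge1,\qquad \nu\int_0^TG\,dt\le E,\quad\text{where }G=\int\theta|\nabla u|^2 .
\end{equation}
We record the cancellation in pointwise form, since it will be localized in Section 3.

\begin{proposition}[The cancellation]\label{prop-id}
For smooth $u$ and $\theta>0$ in three dimensions,
\begin{align}
\Delta u\cdot\dv(\theta\nabla u)+H\Delta\theta&=\theta|\nabla^2u|^2+\dv J_1+\Delta(\theta H),\label{id1}\\
\Delta\theta\,\cP\theta&\ge\tfrac13\theta|\nabla^2\theta|^2+\dv J_2+\tfrac23\Delta(\theta q),\label{id2}
\end{align}
where $|J_1|+|J_2|\le C\theta|\nabla U||\nabla^2U|$.
\end{proposition}

\pf{Proof.} Since $\Delta H=|\nabla^2u|^2+\nabla u:\nabla\Delta u$, we have
$$\Delta u\cdot\dv(\theta\nabla u)=\dv(\theta\Delta u_j\nabla u_j)+\theta|\nabla^2u|^2-\theta\Delta H .$$
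Also $H\Delta\theta-\theta\Delta H=\Delta(\theta H)-2\dv(\theta\nabla H)$. This gives \eqref{id1} with $J_1=\theta(\Delta u_j\nabla u_j-2\nabla H)$. The same identity with the scalar $\theta$ in place of $u$ reads
$$\theta(\Delta\theta)^2+\tfrac32q\Delta\theta=\theta|\nabla^2\theta|^2+\dv(\theta\Delta\theta\nabla\theta-\theta\nabla q)+\tfrac12\Delta(\theta q).$$
Multiply it by $4/3$, subtract $\frac13\theta(\Delta\theta)^2$, and use $(\Delta\theta)^2\le3|\nabla^2\theta|^2$. \done

\pf{Proof of Theorem \ref{thm-bound}.} Constants depend on $\nu$ and $\kappa$. Put
$$D=\int\theta|\nabla^2U|^2,\qquad N=\int|u|^2|\nabla U|^2,\qquad Z=\int\theta|u|^2,\qquad \cR=\|\theta\nabla u\|_2^2+\|u\|_4^4 .$$

\st{Step 1: the differential inequality.} Test \eqref{NS} against $-\Delta u$ and \eqref{Thet} against $-\Delta\theta$. Proposition \ref{prop-id} gives
$$\tfrac12Y'+\int\theta\Big(\nu|\nabla^2u|^2+\frac\kappa3|\nabla^2\theta|^2\Big)\le\int(u\cdot\nabla U)\cdot\Delta U\le C(ND)^{1/2}.$$
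Hence $Y'+cD\le CN$. To control $N$ we differentiate $Z$. As $\cP\theta=\dv(\theta\nabla\theta)+q$,
$$\int|u|^2\partial_t\theta=\int|u|^2(\kappa q+\nu H)-\kappa\int\theta\nabla\theta\cdot\nabla|u|^2-\int|u|^2u\cdot\nabla\theta\ge cN-C(N\cR)^{1/2}.$$
The Leray projection commutes with derivatives and is bounded on $L^2$. So \eqref{NS} gives
$$\Big|\int\theta u\cdot\partial_tu\Big|\le\|\nabla(\theta u)\|_2\big(\nu\|\theta\nabla u\|_2+\|u\|_4^2\big)\le C(N+\cR)^{1/2}\cR^{1/2}.$$
Therefore $Z'\ge cN-C\cR$, and for a suitable $C_1$,
\begin{equation}\label{key}
(Y-C_1Z)'+c(D+N)\le C\cR .
\end{equation}

\st{Step 2: the remainder.} We claim that for every $\eta>0$,
\begin{equation}\label{rem}
\cR\le\eta(D+N)+C_\eta E^7 .
\end{equation}
Let $\Theta=\|\theta\|_\infty$. From $\int q^2=-\int\theta\dv(q\nabla\theta)$ we get $\int q^2\le C\int\theta^2|\nabla^2\theta|^2\le C\Theta D$. The Gagliardo-Nirenberg inequality $\Theta\le C\|\nabla\theta\|_4^{6/7}\|\theta\|_2^{1/7}+C\|\theta\|_2$ then yields
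$$\Theta\le CD^{3/11}E^{1/11}+CE^{1/2}.$$
Next, $\int\theta^2q=-\frac13\int\theta^3\Delta\theta\le C(\Theta^3ED)^{1/2}$. Consequently
\begin{align*}
\int\theta^2|\nabla u|^2&=-\int\theta^2u\cdot\Delta u-2\int\theta u_j\nabla\theta\cdot\nabla u_j\le C(\Theta^3ED)^{1/2}+2N^{1/2}\Big(\int\theta^2q\Big)^{1/2}\\
&\le\eta N+C_\eta\big(D^{10/11}E^{7/11}+D^{1/2}E^{5/4}\big).
\end{align*}
Finally $\|u\|_4^4\le C\|u\|_2^{5/2}D^{3/4}\le\eta D+C_\eta\|u\|_2^{10}$. Young's inequality proves \eqref{rem}.

\st{Step 3: the enstrophy bound.} We have $Z\le\|\theta\|_2\|u\|_4^2\le CE^{3/4}Y^{3/4}$. So for a suitable $C_2$, the function $F=Y-C_1Z+C_2E^3$ satisfies $Y/2\le F\le Y+C_2E^3$. By \eqref{key} and \eqref{rem},
\begin{equation}\label{F}
F'+c(D+N)\le CE^7 .
\end{equation}
Since $Y^2\le CED$, this implies $F'+cF^2/E\le CE^7$. Comparison with the corresponding ODE gives \eqref{main-1}.

To integrate in time, we bound $\cR$ differently. H\"older's inequality gives
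$$\int\theta^2|\nabla u|^2\le G^{2/3}\|\theta\|_6^{4/3}\|\nabla u\|_6^{2/3}\le\eta D+C_\eta(Y+E)G,$$
and $\|u\|_2^{10}\le CE^4G$. Inserting these bounds in \eqref{key} and using \eqref{energy} and \eqref{main-1}, we find
\begin{equation}\label{DN}
\int_0^T(D+N)\,dt\le CE\big(Y(0)+E^4\big).
\end{equation}

\st{Step 4: the quartic term.} We may assume $s\le1/2$, and constants now depend on $s$. Put
$$\sigma=s/2,\qquad Q=\int\theta^{-1-\sigma}q^2,\qquad X=\int\theta^{-1-s}|\nabla U|^4 .$$
Since $\sigma Q=\int\theta^{-\sigma}\dv(q\nabla\theta)\le C(QD)^{1/2}$, we have $Q\le CD$. With $f=\theta^{-s}$,
\begin{align*}
\frac{d}{dt}\int fH={}&-s\int\theta^{-1-s}(\kappa\cP\theta+\nu H)H-\nu\int\dv(f\nabla u)\cdot\dv(\theta\nabla u)\\
&-\int f\,\partial_iu_k\,\partial_ku_j\,\partial_iu_j-\int f\,\partial_iu_j\,\partial_{ij}p .
\end{align*}
By Cauchy-Schwarz and $Q\le CD$, the first three terms add up to at most
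$$-cX+CD+C(DX)^{1/2}+C(GX)^{1/2}.$$
Write $p=p_0+\nu\Pi[\theta]$, where $\|\nabla p_0\|_2\le N^{1/2}$ and $\Pi[a]=\Delta^{-1}\partial_i(\partial_ja\,\partial_iu_j)$. After an integration by parts in $x_j$, the contribution of $p_0$ is at most $C(QX)^{1/4}N^{1/2}$. For $\Pi$ we need only the unweighted Calder\'on-Zygmund bounds
$$\|\nabla\Pi[a]\|_2\le\big\||\nabla a||\nabla u|\big\|_2,\qquad\|\nabla^2\Pi[a]\|_{4/3}\le C\big\||\nabla^2a||\nabla u|+|\nabla a||\nabla^2u|\big\|_{4/3}.$$

Decompose $f=\sum_{k\ge0}f_k(\theta)$, with $f_k$ supported in $[2^{k-1},2^{k+1}]$ and $|f_k|+2^k|f_k'|\le C2^{-ks}$. For each $k$ write $\theta=a_k(\theta)+b_k(\theta)$, where $a_k'=0$ above $2^{k+1}$, $b_k'=0$ below $2^k$, and $|a_k'|+|b_k'|+\theta|b_k''|\le C$. For the cold part we integrate by parts:
$$\Big|\int f_k\partial_iu_j\,\partial_{ij}\Pi[a_k]\Big|\le C2^{-k(1+s)}\int_{\{\theta\le2^{k+1}\}}q|\nabla u|^2\le C2^{-ks/4}(QX)^{1/2}.$$
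For the hot part we do not:
\begin{align*}
\Big|\int f_k\partial_iu_j\,\partial_{ij}\Pi[b_k]\Big|&\le C\|f_k\nabla u\|_4\,\big\|\theta^{\frac{1-\sigma}2}(|\nabla^2U|+q/\theta)\big\|_2\,\big\|\theta^{-\frac{1-\sigma}2}\nabla U\big\|_{L^4(\{\theta\ge2^k\})}\\
&\le C\,2^{k(1-3s)/4}X^{1/4}\cdot D^{1/2}\cdot2^{-k(1-2s)/4}X^{1/4}=C2^{-ks/4}(DX)^{1/2}.
\end{align*}
Both bounds are summable in $k$. Thus
\begin{equation}\label{quart}
\frac d{dt}\int fH+cX\le C(D+N+G),
\end{equation}
and \eqref{main-2} follows from \eqref{energy} and \eqref{DN}. \done

\pf{Proof of Corollary \ref{cor}.} Let $P_n$ be the $L^2$ projection onto divergence-free, mean-zero trigonometric polynomials of degree at most $n$. Replace \eqref{NS} by
$$\partial_tu=P_n\big(\nu\dv(\theta\nabla u)-u\cdot\nabla u\big),\qquad u(0)=P_nu_0,$$
keep \eqref{Thet}, and mollify $\theta_0$. Then \eqref{energy} still holds, so $u$ is bounded in every $C^k$. By the maximum principle, $\theta$ is bounded on finite time intervals. Equation \eqref{Temp} is therefore uniformly parabolic, and the De Giorgi-Nash and Schauder estimates \cite{LSU} show that the approximate solution is global and smooth.

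Steps 1--3 apply unchanged, because $P_n$ is an orthogonal projection commuting with derivatives. Hence the approximations are bounded in $L^\infty H^1\cap L^2_{\rm loc}H^2$, and their time derivatives are bounded in $L^2_{\rm loc}H^{-1}$. By the Aubin-Lions lemma, a subsequence converges in $L^2_{\rm loc}H^1\cap C_{\rm loc}L^2$. This suffices to pass to the limit in every term. The bound on $\partial_tU$ is read off from the equations. \done

\rmk{1} Estimate \eqref{main-1} also holds for the symmetric stress, that is, with $\theta\nabla u$ replaced by $2\theta\DD$ and $H$ by $|\DD|^2$, where $\DD=\frac12(\nabla u+\nabla u^T)$. Indeed,
$$\int\big(\Delta u\cdot\dv(2\theta\DD)+|\DD|^2\Delta\theta\big)=2\int\theta|\nabla\DD|^2,\qquad|\nabla^2u|\le C|\nabla\DD| .$$
The only other new ingredient is a weighted Korn inequality. With $a=\frac12\nabla|u|^2$ and $b=u\cdot\nabla u$ we have $a+b=2\DD u$, so an integration by parts gives
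$$\int|u|^2|\nabla u|^2=2\int|u|^2|\DD|^2+2\int a\cdot b\le4\int|u|^2|\DD|^2 .$$

\section{Thermal NSE: Global Regularity}

\noindent Put $\eps=\nu/\kappa$, and assume $\eps\le1$. Replacing $U$ by $(\sqrt\eps\,u,\theta)(x,t/\nu)$, we obtain
\begin{equation}\label{S}
\begin{aligned}
&\partial_tu+\delta u\cdot\nabla u+\nabla p=\dv(\theta\nabla u),\qquad\dv u=0,\\
&\eps(\partial_t\theta+\delta u\cdot\nabla\theta)=\cP\theta+H,
\end{aligned}
\end{equation}
with $\delta=(\nu\sqrt\eps)^{-1}$. The second equation is equivalent to
\begin{equation}\label{PM}
\eps(\partial_t+\delta u\cdot\nabla)\theta^2=\tfrac23\Delta\theta^3+2\theta H .
\end{equation}
The rescaling $U\mapsto A^{-1}U(\ell x,\ell^2t/A)$ preserves $\eps$ and replaces $\delta$ by $\delta\ell$. We write $\omega=\curl u$ and $\lambda(t)=1+\theta(0,t)$, and $[\,\cdot\,]_\alpha$ denotes the H\"older seminorm in space.

We use the interior estimate for the porous medium equation (\cite{DF}; see also \cite[Chapter 7]{Vaz}). It provides absolute constants $\alpha_0\in(0,1)$ and $C$ such that every continuous weak solution $0\le w\le1$ of $\partial_\tau w=\frac23\Delta w^{3/2}$ in $B_1\times(-1,0]$ satisfies
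\begin{equation}\label{DF}
|w(x,0)-w(0,0)|\le C|x|^{\alpha_0},\qquad|x|\le1/2 .
\end{equation}
From now on, $\alpha=\min\{\alpha_0/3,1/10\}$.

\begin{proposition}[Local smoothing, uniformly in $\eps$]\label{prop-smooth}
Let $M,R\ge1$. Let $U$ be a smooth solution of \eqref{S} on $B_{4R}\times[t_0,t_1]$ with $\theta\ge1/M$ and with $\delta,|u|,[U]_\alpha\le M$. If $\int_{t_0}^{t_1}\lambda\,dt\ge1/M$, then $|\nabla^kU(\cdot,t_1)|\le C(k,M,R)$ on $B_R$ for all $k\ge1$.
\end{proposition}

\pf{Proof.} On $B_{4R}$, $\theta$ is comparable to $\lambda$, and $W=(u,\theta-\theta(0,t))$ is bounded in $C^\alpha$. Fix $m\ge2$ and let $Q_r=(-r,r)^3$ for $R\le r\le2R$. Apply the Gagliardo-Nirenberg inequalities on a cube $Q$ of side $h\le1$, on which $\osc W\le Ch^\alpha$. For $1\le j\le m-1$ they give
$$\big\||\nabla^jW||\nabla^{m-j}W|\big\|_{L^2(Q)}\le Ch^\alpha\big(\|\nabla^mW\|_{L^2(Q)}+h^{3/2-m}\big).$$
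Tiling $Q_r$ by such cubes, we find an exponent $m'$ such that for all $0<\eta<1$,
\begin{equation}\label{interp}
\|W\|_{H^{m-1}(Q_r)}+\sum_{j=1}^{m-1}\big\||\nabla^jW||\nabla^{m-j}W|\big\|_{L^2(Q_r)}\le\eta\|\nabla^mW\|_{L^2(Q_r)}+C\eta^{-m'}.
\end{equation}
The vorticity satisfies
$$\partial_t\omega=\dv(\theta\nabla\omega)+\partial_i(\nabla\theta\times\partial_iu)-\delta\curl(u\cdot\nabla u).$$
Hence $\Xi=(\Xi_1,\Xi_2)=(\nabla^{m-2}\omega,\nabla^{m-1}\theta)$ solves
$$(\partial_t\Xi_1,\eps\partial_t\Xi_2)=\dv(\theta\nabla\Xi+\mathcal F),$$
where $\|\mathcal F\|_{L^2(Q_r)}$ is at most a constant times the left side of \eqref{interp}.

Use the time variable $\sigma=-\int_t^{t_1}\lambda$, and let $g(r)$ be the integral of $|\nabla^mW|^2dx\,d\sigma$ over the cylinder $\mathcal C_r=Q_r\times(-r/(2RM),0]$. Test the equation against $\chi^2\Xi$, where $\chi$ is a cutoff between $\mathcal C_r$ and $\mathcal C_{r'}$. Since $\dv u=0$,
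$$\int\chi^2|\nabla^mu|^2\le C\int\chi^2|\nabla^{m-1}\omega|^2+C\int|\nabla\chi|^2|\nabla^{m-1}u|^2 .$$
Taking $\eta=c(r'-r)$ in \eqref{interp}, we obtain
$$\sup_{\sigma}\int_{Q_r}|\Xi_1|^2+g(r)\le\tfrac12g(r')+C(r'-r)^{-2m'-2},\qquad R\le r<r'\le2R,$$
where the supremum is over the time interval of $\mathcal C_r$. Iterating over radii \cite[Chapter V, Lemma 3.1]{Gia} bounds the left side for $r=7R/4$. As $m$ is arbitrary, all spatial derivatives of $u$ are bounded on $\mathcal C_{3R/2}$. Now repeat the argument for $\Xi_2$ alone, in the time variable $\sigma/\eps$. This bounds $\int|\Xi_2|^2$ at time $t_1$ and completes the proof. \done

A \emph{blow-up sequence} is a sequence of smooth solutions $U_n$ of \eqref{S} on $\RR^3\times[-n,0]$, with parameters $\eps_n\in(0,1]$ and $\delta_n>0$, such that for some $M\ge1$ and all $x,t$,
\begin{equation}\label{BU}
\begin{gathered}
u_n(0,t)=0,\qquad n\delta_n\le\min\{1,\theta_n\},\qquad[U_n(\cdot,t)]_\alpha\le M,\\
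\int_{B_r(x)}|\nabla u_n(\cdot,t)|^2\le Mr^{1+2\alpha}\quad\text{for }0<r\le n .
\end{gathered}
\end{equation}
We usually omit the index $n$. Statements about a fixed ball are meant for large $n$, and $C,c$ depend only on $M$. Note that $|u|\le M|x|^\alpha$, so $\delta|u|/\theta\to0$ locally uniformly.

Let $\zeta_R(x)=\zeta_1(x/R)$ be a cutoff that equals $1$ on $B_R$ and is supported in $B_{2R}$. Write $\langle\cdot\rangle_{x,L}$ for the average with weight $\zeta_{L/2}(\cdot-x)$, and put
$$F_R=\int\zeta_R^4(|\omega|^2+\eps q),\qquad D_R=\int\zeta_R^4\,\theta|\nabla^2U|^2 .$$

\begin{proposition}[Local balance laws]\label{prop-loc}
Along a blow-up sequence, for $L>0$, $R\ge1$ and $\phi\in C_c^\infty(\RR^3)$,
\begin{gather}
\Big|\eps\frac d{dt}\langle\theta^2\rangle_{x,L}\Big|\le CL^{\alpha-2}\big(\langle\theta^2\rangle_{x,L}+L^{2\alpha}\big),\label{V}\\
\eps\frac d{dt}\int\phi\theta=\int\phi(q+H)+\frac12\int\theta^2\Delta\phi+\eps\delta\int\theta u\cdot\nabla\phi,\label{Q}\\
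F_R'+cD_R\le CR^{-2}\int_{B_{2R}}\theta\,(H+R^{2\alpha-2})\le CR^{3\alpha-1}\lambda.\label{Cacc}
\end{gather}
In particular, $\theta(x,t)+L^\alpha$ changes by at most a factor $C$ over a time interval of length $\eps L^{2-\alpha}$.
\end{proposition}

\pf{Proof.} Let $m=\theta(x,t)+L^\alpha$, so that $m^2$ is comparable to $\langle\theta^2\rangle_{x,L}+L^{2\alpha}$. On $B_L(x)$ we have $\osc\theta^j\le CL^\alpha m^{j-1}$ for $j=2,3$, and $\delta|u|\le\theta/L$. Averaging \eqref{PM} and integrating by parts gives \eqref{V}. Identity \eqref{Q} follows from $\cP\theta=\frac12\Delta\theta^2+q$.

For \eqref{Cacc}, let $\zeta=\zeta_R$, $\rho=\zeta^4$, $w=\dv(\theta\nabla u)-\delta u\cdot\nabla u$ and $z=\cP\theta+H-\eps\delta u\cdot\nabla\theta$. Since $\partial_t\omega=\curl w$ and $\eps\partial_t\theta=z$,
$$\tfrac12F_R'=-\int\rho\,(w\cdot\Delta u+z\Delta\theta)+\int w\cdot(\nabla\rho\times\omega)-\int z\nabla\rho\cdot\nabla\theta .$$
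Apply Proposition \ref{prop-id} to the first integral. In the other two, integrate by parts:
\begin{align*}
\int\dv(\theta\nabla u)\cdot(\nabla\rho\times\omega)&=-\int\theta\nabla u:\nabla(\nabla\rho\times\omega),\\
\int(2q+H)\nabla\rho\cdot\nabla\theta&=-\int\theta\dv\big((2q+H)\nabla\rho\big).
\end{align*}
Using $\delta|u|\le\theta/R$ for the transport terms, we arrive at
$$\tfrac12F_R'+\tfrac13D_R\le C\int\theta|\nabla U|\big(R^{-1}\zeta^3|\nabla^2U|+R^{-2}\zeta^2|\nabla U|\big).$$
Thus $F_R'+cD_R\le CR^{-2}\int\zeta^2\theta(H+q)$. To remove $q$, let $\mu$ be the minimum of $\theta$ on $\overline B_{2R}$. There $0\le\theta^2-\mu^2\le CR^\alpha\theta$, so
$$\int\zeta^2\theta q=-\frac12\int(\theta^2-\mu^2)\dv(\zeta^2\nabla\theta)\le CR^\alpha\int\theta\big(\zeta^2|\Delta\theta|+R^{-1}\zeta|\nabla\theta|\big).$$
It follows that $R^{-2}\int\zeta^2\theta q\le\eta D_R+C_\eta R^{2\alpha-4}\int_{B_{2R}}\theta$. This proves the first inequality in \eqref{Cacc}. The second follows from \eqref{BU}. \done

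\begin{proposition}[The temperature does not concentrate alone]\label{prop-T}
There is no blow-up sequence such that $\osc_{B_1}\theta_n(\cdot,0)\ge1$ and $\sup_t\int_{B_R}H_n\to0$ for every $R$.
\end{proposition}

\pf{Proof.} Suppose there is one. We may assume that $\Theta_n=\theta_n(0,0)$ is bounded or tends to infinity.

In the first case, use the time $\tau=t/\eps_n$. By \eqref{V}, the $\theta_n$ are locally bounded. By \eqref{V} with small $L$ and the H\"older bound, they are equicontinuous. By \eqref{Q}, $\nabla\theta_n$ is bounded in $L^2_{\rm loc}$. So a subsequence converges locally uniformly on $\RR^3\times(-\infty,0]$ to some $\theta$, and by \eqref{PM}, $w=\theta^2$ is a weak solution of $\partial_\tau w=\frac23\Delta w^{3/2}$. For large $L$ we have $\theta\le CL^\alpha$ on $B_L\times(-L^{2-\alpha},0]$. The rescaled form of \eqref{DF} gives $\osc_{B_1}w(\cdot,0)\le CL^{2\alpha-\alpha_0}$. Letting $L\to\infty$ gives a contradiction.

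In the second case, put $w_n(x,\tau)=\theta_n(x,\eps_n\tau/\Theta_n)-\Theta_n$. By \eqref{V}, $|\partial_\tau\langle\theta_n^2\rangle_{x,L}|\le C(L)\Theta_n$ on compact sets. Hence the $w_n$ are locally bounded and equicontinuous. Dividing \eqref{PM} by $2\Theta_n^2$, we see that a subsequence converges to a solution $w$ of the heat equation on $\RR^3\times(-\infty,0]$ with $[w(\cdot,\tau)]_\alpha\le M$. By interior gradient estimates, $w$ is constant in space. This is again a contradiction. \done

The next inequality is the reason for taking $\eps$ small. For $\zeta\in C_c^\infty(B_R)$ define
$$\cJ_\zeta(U)=\int\zeta^2\Delta u\cdot(\Delta-\nabla\dv)\dv(\theta\nabla u).$$
This is the viscous contribution to $\frac12\frac d{dt}\int\zeta^2|\Delta u|^2$. If $\dv u=0$, then $\dv\dv(\theta\nabla u)=\partial_i(\partial_j\theta\,\partial_iu_j)$, and an integration by parts gives
\begin{equation}\label{J}
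\cJ_\zeta\le-\int\zeta^2\nabla\Delta u:\Delta(\theta\nabla u)+C\int|\zeta\nabla\zeta||\Delta u|\big(\theta|\nabla\Delta u|+|\nabla U||\nabla^2U|\big).
\end{equation}

\begin{proposition}[Coercivity for a relaxed temperature]\label{prop-H2}
If $U$ is smooth, $\dv u=0$, $\theta>0$ and $\cP\theta+H=0$ in $B_R$, then
$$\cJ_\zeta(U)\le C\int|\nabla\zeta|^2\theta|\nabla^2U|^2$$
with an absolute constant $C$.
\end{proposition}

\pf{Proof.} Let $V=-\Delta\theta$. Then $\theta V=2q+H$, so $V\ge0$, $q\le\theta V/2$ and $|\nabla U|^2\le2\theta V$. Using $\nabla u:\nabla\Delta u=\Delta H-|\nabla^2u|^2$ and Young's inequality,
\begin{align*}
\nabla\Delta u:\Delta(\theta\nabla u)&=\theta|\nabla\Delta u|^2+2\partial_k\theta\,\partial_k\nabla u:\nabla\Delta u+V|\nabla^2u|^2-V\Delta H\\
&\ge\tfrac14\theta|\nabla\Delta u|^2+\tfrac13V|\nabla^2u|^2-V\Delta H .
\end{align*}
From $H=\theta V-2q$ we get $\Delta H=\theta\Delta V+6\nabla\theta\cdot\nabla V-V^2-4|\nabla^2\theta|^2$. With $J=\theta V\nabla V+2V^2\nabla\theta$, this gives
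$$-V\Delta H=\theta|\nabla V|^2-V\nabla\theta\cdot\nabla V-V^3+4V|\nabla^2\theta|^2-\dv J .$$
Now $V|\nabla\theta||\nabla V|\le\frac12\theta|\nabla V|^2+\frac14V^3$ and $V^2\le3|\nabla^2\theta|^2$. Therefore
$$\nabla\Delta u:\Delta(\theta\nabla u)\ge\tfrac14\mathcal G-\dv J,\qquad\mathcal G=\theta|\nabla\Delta u|^2+\theta|\nabla V|^2+V|\nabla^2U|^2 .$$
Both $|J|$ and $|\Delta u|(\theta|\nabla\Delta u|+|\nabla U||\nabla^2U|)$ are at most $C\theta^{1/2}|\nabla^2U|\mathcal G^{1/2}$. Insert these bounds in \eqref{J} and apply Young's inequality. \done

\begin{proposition}[The vorticity does not concentrate]\label{prop-V}
There is no blow-up sequence such that $\eps_n\to0$ and $\int_{B_1}|\omega_n(\cdot,0)|^2\ge1$.
\end{proposition}

\pf{Proof.} Suppose there is one. Let $I(\sigma)$ be the interval of times $t\le0$ with $\int_t^0\lambda\le\sigma$. Its length is at most $\sigma$. Fix $R_1\ge1$, to be chosen in Step 5. By \eqref{Cacc},
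\begin{equation}\label{Flow}
F_{R_1}\ge\tfrac12\quad\text{on }I(S),\qquad S=cR_1^{1-3\alpha}.
\end{equation}
Put $I=I(S/4)$. Below, $R\ge1$ is arbitrary. The constants $C_R,c_R$ and the rates in $o(1)$ may depend on $R$ and $R_1$, while $C,c$ do not. We will use the following consequence of \eqref{V}:

\smallskip
\noindent$(*)$ If $t\in I(\sigma)$ and $\lambda(t)\le\Lambda$, then for fixed $\tau_0$ we have $\lambda\le C(\Lambda,\tau_0)$ on $[t-\eps\tau_0,t]$. In particular this interval lies in $I(\sigma+o(1))$.

\st{Step 1: $\theta\ge c_R$ on $B_R\times I(3S/4)$.} Use the time $\tau=t/\eps$. With $\phi=\zeta_{R_1}^4$, \eqref{Flow} gives $\int\phi(q+H)\ge1/8$. So by \eqref{Q},
$$\frac d{d\tau}\int\phi\theta\ge\frac18-C_{R_1}\sup_{B_{2R_1}}\theta^2\quad\text{on }I(S).$$
Hence there is $b>0$, independent of $n$, such that every unit $\tau$-interval in $I(S)$ contains a time $\tau_*$ with $\theta(x_*,\tau_*)\ge b$ for some $x_*\in B_{2R_1}$. For a small $k=k(b,M)>0$, the function
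$$\psi=k\,\xi^{-1/2}-\frac{|x-x_*|^2}{15\xi},\qquad\xi=1+\tau-\tau_*,$$
lies strictly below $\theta$ at time $\tau_*$. It satisfies
$$\partial_\tau\psi-\cP\psi=-\frac\psi{10\xi}-\frac{|x-x_*|^2}{450\xi^2}.$$
At a first point of contact we would have $\psi=\theta>0$ and, by \eqref{S},
$$\partial_\tau\psi-\cP\psi\ge-\delta|u||\nabla\psi|\ge-o(1)\psi .$$
So for large $n$ there is no contact in any fixed bounded range of $\xi$. Choose $\tau_1$ so large that $\psi\ge c_R$ on $B_R$ for $\tau_1\le\xi\le\tau_1+1$.

Now let $t\in I(3S/4)$. If $\theta(0,t)\ge1+MR^\alpha$, then $\theta\ge1$ on $B_R$. Otherwise $[t-\eps\tau_1,t]\subset I(S)$ by $(*)$, and we take $\tau_*$ in the first unit $\tau$-interval of it. This proves the claim. Proposition \ref{prop-smooth} now gives
\begin{equation}\label{smooth}
|\nabla^kU|\le C_{R,k}\quad\text{on }B_R\times I(S/2),\qquad k\ge1 .
\end{equation}

\st{Step 2: the temperature relaxes.} Let $y=\cP\theta+H$. We claim that for all $\Lambda,\beta>0$,
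\begin{equation}\label{relax}
\big|\{t\in I:\ \lambda(t)\le\Lambda,\ \|y(\cdot,t)\|_{L^\infty(B_R)}>\beta\}\big|\to0 .
\end{equation}
Take $L\ge R$ with $L^\alpha\ge\Lambda$, and any $t_n\in I$ with $\lambda(t_n)\le\Lambda$. By $(*)$, Step 1 and \eqref{smooth}, a subsequence of $\theta_n(x,t_n+\eps_n\tau)$ converges, with all spatial derivatives, locally uniformly on $\RR^3\times(-\infty,0]$.

In these intervals $\partial_t\omega$ is locally bounded. So if $\tau_n\le0$ is bounded, any subsequential limit of $u_n(\cdot,t_n+\eps_n\tau_n)-u_n(\cdot,t_n)$ is curl-free, divergence-free and bounded by $2M|x|^\alpha$. It therefore vanishes. Thus, along a further subsequence, $H_n(x,t_n+\eps_n\tau)$ converges to a function of $x$ alone. The limits, still denoted by $\theta$ and $H$, satisfy $\partial_\tau\theta=\cP\theta+H(x)$, and hence
$$\theta^3(\partial_\tau\theta)^2=\dv(\theta^4\partial_\tau\theta\,\nabla\theta)-\partial_\tau\big(\tfrac12\theta^4q-\tfrac14\theta^4H\big).$$

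By \eqref{V}, $\theta\le CL^\alpha$ on $B_{4L}\times[-2L^{2-\alpha},0]$. By \eqref{Q}, the integral of $q+H$ over $B_{2L}\times[-2L^{2-\alpha},0]$ is at most $CL^{3+\alpha}$. Let $\chi$ be a cutoff between the latter cylinder and $B_L\times[-L^{2-\alpha},0]$. The identity above gives
$$\iint\chi^2\theta^3(\partial_\tau\theta)^2\le C\iint\big(|\nabla\chi|^2\theta^5+|\partial_\tau\chi|\theta^4\big)(q+H)+\int_{B_{2L}}\theta^4H\Big|_{\tau=0}\le CL^{1+6\alpha}.$$
Since the $t_n$ were arbitrary, the following holds for large $n$. For every $t\in I$ with $\lambda(t)\le\Lambda$, the average of $\int_{B_R}\theta^3y^2$ over $[t-\eps L^{2-\alpha},t]$ is at most $CL^{7\alpha-1}$.

Starting from the right, cover the compact set $\{t\in I:\lambda\le\Lambda\}$ by such intervals with disjoint interiors. Their total length is at most $S+o(1)$, so
$$\limsup_{n\to\infty}\int_{I\cap\{\lambda\le\Lambda\}}\int_{B_R}\theta^3y^2\le CSL^{7\alpha-1}.$$
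Let $L\to\infty$. On this set $\theta\ge c_R$ and $\nabla y$ is bounded, so \eqref{relax} follows.

\st{Step 3: superharmonicity.} Let $\mu_R(t)$ be the minimum of $\theta(\cdot,t)$ on $\overline B_{2R}$. We claim that
\begin{equation}\label{ell}
\int_{B_{2R}}\theta\le CR^3\mu_R,\qquad\int_{B_{2R}}\theta H\le CR\,\mu_R\min\{\mu_R,R^\alpha\}^2
\end{equation}
for $t\in I$ outside a set of $\lambda\,dt$-measure $o(1)$.

If $\mu_R\ge R^\alpha$, then $\theta\le C\mu_R$ on $B_{2R}$, and \eqref{ell} follows from \eqref{BU}. If $\mu_R<R^\alpha$, then $\lambda\le CR^\alpha$. We have $-\Delta\theta^3=3\theta H-3\theta y$. Therefore
$$w=\theta^3+\tfrac12\|\theta y\|_{L^\infty(B_{8R})}(64R^2-|x|^2)$$
is positive and satisfies $-\Delta w\ge3\theta H$ in $B_{8R}$. The mean value inequality at a minimum point, and a test against a cutoff, give
$$R^{-3}\int_{B_{3R}}w+R^{-1}\int_{B_{2R}}(-\Delta w)\le C\min_{\overline B_{2R}}w .$$
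By \eqref{relax} and $\mu_R\ge c_R$, the right side is at most $C\mu_R^3$ outside a set of times of measure $o(1)$. This proves \eqref{ell}.

\st{Step 4: second derivatives.} Let $R\ge2$ and $\Phi=\int\zeta_{R/2}^2|\Delta u|^2$. We claim that
\begin{equation}\label{Phi}
\int_I\big(\Phi'-CR^{-2}D_R\big)_+dt\to0 .
\end{equation}
By \eqref{smooth}, $\Phi'=2\cJ_{\zeta_{R/2}}(U)+o(1)$ uniformly on $I$. In \eqref{J}, the terms containing an undifferentiated $\theta$ add up to at most $CR^{-2}D_R$, by Young's inequality. The others are bounded by $C_R$. So the integrand in \eqref{Phi} is bounded uniformly in $n$ and $t$, and the times with $\lambda>\Lambda$ contribute at most $C_RS/\Lambda$.

Suppose that $t_n\in I$, $\lambda(t_n)\le\Lambda$ and $\|y(\cdot,t_n)\|_{L^\infty(B_R)}\to0$. Then $U_n(\cdot,t_n)$ is precompact in $C^4(\overline B_R)$, and Proposition \ref{prop-H2} applies to every limit. So the integrand at $t_n$ tends to zero. By \eqref{relax}, the integrand tends to zero in measure on $\{\lambda\le\Lambda\}$. Letting $n\to\infty$ and then $\Lambda\to\infty$ proves \eqref{Phi}.

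\st{Step 5: conclusion.} Fix $R\ge2$ and take $R_1\ge R$. By \eqref{Flow} and \eqref{smooth}, $\int_{B_{2R_1}}H\ge1/8-o(1)$ on $I$. Whenever \eqref{ell} holds for the radius $R_1$, it follows that $\mu_{R_1}\ge cR_1^{-1/2}$, and so
$$\lambda\le\mu_{R_1}+CR_1^\alpha\le CR_1^{1/2+\alpha}\mu_{R_1}.$$
Since $\int_I\lambda\,dt=S/4$, we obtain for large $n$
$$\int_I\mu_R\,dt\ge\int_I\mu_{R_1}dt\ge cR_1^{1/2-4\alpha}.$$
Choose $R_1$ so that the right side exceeds $R^2$. Then pick $t_1\in I$ with $\int_{t_1}^0\mu_R\,dt=R^2$.

By \eqref{BU} and \eqref{smooth}, $F_R(t_1)\le CR^{1+2\alpha}$. Integrate \eqref{Cacc} over $[t_1,0]$, using \eqref{ell} where it holds and the last bound in \eqref{Cacc} elsewhere. This gives
$$\int_{t_1}^0D_R\,dt\le CR^{1+2\alpha}+CR^{2\alpha-1}\int_{t_1}^0\mu_R\,dt+o(1)\le CR^{1+2\alpha}.$$
As $\mu_R\Phi\le3D_R$, there is $t_2\in[t_1,0]$ with $\Phi(t_2)\le CR^{2\alpha-1}$. Integrating \eqref{Phi} over $[t_2,0]$, we conclude that
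$$\limsup_{n\to\infty}\int_{B_{R/2}}|\Delta u_n(\cdot,0)|^2\le CR^{2\alpha-1}\qquad\text{for every }R\ge2 .$$
By \eqref{smooth}, a subsequence of $u_n(\cdot,0)$ converges in $C^2_{\rm loc}$. The limit is harmonic on $\RR^3$ and bounded by $M|x|^\alpha$, so it is zero. This contradicts $\int_{B_1}|\omega_n(\cdot,0)|^2\ge1$. \done

\pf{Proof of Theorem \ref{thm-reg}.} The standard $H^k$ energy method gives a unique maximal smooth solution on an interval $[0,T^*)$, and some $H^k$ norm is unbounded if $T^*<\infty$. We call the corresponding solution of \eqref{S} \emph{singular} if $T^*<\infty$. For periodic $f$ set
$$\|f\|_*=\sup_{x,\ 0<r\le1}r^{-1/2-\alpha}\|f\|_{L^2(B_r(x))}.$$
Singular integrals are bounded in this Morrey norm \cite{CF}. With Morrey's lemma, this gives
$$[u]_\alpha\le C\|\nabla u\|_*\le C\|\omega\|_* .$$
For $0<\eta\le1$ let $\Lambda(t)=\max\{\|\omega\|_*,\eta[\theta]_\alpha\}$. By Proposition \ref{prop-smooth}, $\Lambda$ is unbounded for a singular solution. So there are \emph{record times} $t_*\to T^*$ with $\Lambda(t_*)=\max_{[0,t_*]}\Lambda\to\infty$. Each has one of two types.

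\smallskip
\noindent\emph{Vorticity type:} $\Lambda(t_*)=\|\omega\|_*$, attained on a ball $B_\ell(x_0)$. Put $A=\ell^{-1/2}\|\omega\|_{L^2(B_\ell(x_0))}$.

\noindent\emph{Temperature type:} $\Lambda(t_*)=\eta[\theta]_\alpha$, attained at points $x_0,x_1$ with $\ell=|x_0-x_1|\le1$. Put $A=\theta(x_0)-\theta(x_1)$, labeling the points so that $A>0$.
\smallskip

In both cases $A\ge\Lambda(t_*)\ell^\alpha$. Theorem \ref{thm-bound} gives $A\le C'\ell^{-1/2}$, where $C'$ depends on the solution but not on $t_*$. This is immediate for the first type. For the second, $\theta\ge A/2$ on $B_{c\ell}(x_0)$, while $\|\theta\|_{L^6}$ is bounded. Consequently, as $t_*\to T^*$,
\begin{equation}\label{scales}
\ell\to0,\qquad A\ell\to0,\qquad t_*A/\ell^2\to\infty .
\end{equation}

Rescale to $A^{-1}U(x_0+\ell x,t_*+\ell^2t/A)$, which solves \eqref{S} with $\delta\ell$ in place of $\delta$ and has $\theta\ge1/A$. Then pass to the frame of the particle $\xi(t)$ with $\xi'=\delta\ell\,u(\xi,t)$ and $\xi(0)=0$. That is, replace $u$ by $u(x+\xi,t)-u(\xi,t)$ and $\theta$ by $\theta(x+\xi,t)$. This changes only the pressure in \eqref{S}, and it achieves $u(0,t)=0$. By \eqref{scales}, for any given $n$, a sufficiently late record time produces a solution on $\RR^3\times[-n,0]$ satisfying \eqref{BU}. More precisely:
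\begin{itemize}
\item for the temperature type, $M$ is absolute, $\osc_{B_1}\theta(\cdot,0)\ge1$, and $\int_{B_r}H\le C\eta^2r^{1+2\alpha}$ for $r\le n$;
\item for the vorticity type, $M$ depends only on $\eta$, and $\int_{B_1}|\omega(\cdot,0)|^2=1$.
\end{itemize}

Suppose that for each $n$, with $\eta=1/n$, some singular solution had arbitrarily late records of temperature type. We would obtain a blow-up sequence contradicting Proposition \ref{prop-T}. Hence there is an absolute $\eta>0$ for which all late records of all singular solutions with $\eps\le1$ are of vorticity type. Fix this $\eta$. If there were singular solutions with $\eps_n\to0$, we would obtain a blow-up sequence contradicting Proposition \ref{prop-V}. So there is an absolute $\eps_0>0$ such that no solution with $\eps\le\eps_0$ is singular. Take $K_0=1+1/\eps_0$. \done

\section{Thermal Reduced Burgers}

\noindent Proposition 3.1 of \cite{T} shows that for every $\gamma\ge2$,
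$$\theta(x,t)\ge\Big(1+\frac{3t}{8\nu}\Big)^{-1},\qquad\|u(\cdot,t)\|_{L^\gamma}\le\|u_0\|_{L^\gamma}.$$
The restriction on $\gamma$ in \cite{T} comes from the bound on the total heat, so we begin there. Constants in this section are as in Theorem \ref{thm-B}.

\begin{proposition}[Total heat]\label{prop-heat}
For every $\gamma\ge2$ we have $\|\theta(\cdot,t)\|_2^2=\|\theta_0\|_2^2+\nu\int_0^tG\le C(1+t)^2$.
\end{proposition}

\pf{Proof.} The equality follows by integrating \eqref{B2}. Let $v=(1+|u|^2)^{1/2}$, and test \eqref{B1} against $\gamma v^{\gamma-2}u$. Since $v^\gamma-v^{\gamma-2}|u|^2=v^{\gamma-2}$,
$$\frac d{dt}\int v^\gamma+\gamma\nu\int\theta v^{\gamma-2}|\nabla u|^2\le\int v^{\gamma-2}\dv u\le\nu\int\theta v^{\gamma-2}|\nabla u|^2+C(1+t)\int v^{\gamma-2}.$$
The last integral is bounded and $v\ge1$. Integrating in time gives the claim. \done

\pf{Proof of Theorem \ref{thm-B}.} Let $m=(1+3T/(8\nu))^{-1}$, and replace $U$ by $m^{-1}U(x,t/m)$. The new solution lives on $[0,mT]$, an interval of bounded length, and has $\theta\ge1$. By Proposition \ref{prop-heat}, the quantities $\frac12\|u\|_2^2+\|\theta\|_2^2$ and $\nu\int G\,dt$ are at most $E:=C(1+T)^4$.

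We follow Section 2. There is now no pressure, and \eqref{Thet} has the additional term $\frac12\theta\dv u$ on the left. In Step 1, the terms containing $\dv u$ contribute at most $C(ND)^{1/2}+C(\cR D)^{1/2}$ to $Y'$. The new terms in $Z'$, and the transport term in $\int\theta u\cdot\partial_tu$, are bounded by $C\int\theta|u|^2|\nabla u|\le C\cR$. So \eqref{key} holds.

Step 2 does not use incompressibility. The mean of $u$ only adds $CE^2$ to $\|u\|_4^4$ and $CE^{3/2}$ to $Z$. Hence \eqref{F} holds. In Step 4, the additional terms are bounded by
$$C\int\theta^{-s}\big(|\nabla u|^3+|u||\nabla u||\nabla^2u|\big)\le C(GX)^{1/2}+C(ND)^{1/2},$$
so \eqref{quart} holds as well. Integrating \eqref{F} and \eqref{quart}, we find for the rescaled solution
$$Y(mT)+\int_0^{mT}(D+X)\,dt\le C\big(Y(0)+E^7\big).$$
Undoing the rescaling multiplies $Y$ and $\int D\,dt$ by $m^2$, and $\int X\,dt$ by $m^{2-s}$. This proves the theorem. \done

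\end{document}
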